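\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\newcommand{\M}{\mathcal M}
\newcommand{\Hs}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Renormings of non-commutative $L^1$-spaces]
{Renormings of non-commutative $L^1$-spaces with the fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a von Neumann algebra. We show that its predual has an
equivalent norm with the fixed point property for nonexpansive mappings if
and only if $\M$ is $\sigma$-finite. The norm can be chosen arbitrarily
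close to the usual one. This extends Lin's theorem on $\ell^1$ and answers
the question whether $L^1[0,1]$ can be renormed to have the fixed point
property. The main tool is the non-commutative Kadec-Pe\l czy\'nski
decomposition. As applications, we renorm the trace class, the Hardy space
$H^1$ and the Fourier algebras of second countable groups, and we determine
which subspaces of $L^1(\mu)$ admit such a norm.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{L}, Lin constructed an equivalent norm on $\ell^1$ for which every
nonexpansive self-map of a nonempty closed bounded convex set has a fixed
point. This was the first non-reflexive Banach space known to have the fixed
point property, and it raised the question of which other classical spaces
can be renormed in this way. Some cannot: Dowling, Lennard and Turett
\cite{DLT} had excluded $\ell^\infty$ and $\ell^1(\Gamma)$ for uncountable
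$\Gamma$. With its usual norm, $L^1[0,1]$ fails the fixed point property
even on weakly compact convex sets \cite{AL}, and a closed subspace has the
property exactly when it is reflexive \cite{MA,DL}. Non-reflexive subspaces
of preduals of von Neumann algebras fail it as well \cite{R2}.

Lin's method was developed by Hern\'andez-Linares and Jap\'on
\cite{HJ1,HJ2}. They renormed the Fourier-Stieltjes algebras of separable
compact groups, and also subspaces of commutative and finite non-commutative
$L^1$-spaces that satisfy a compactness condition for convergence in
measure. An axiomatic treatment of the method is given in \cite{CDF}. The
compactness condition fails in $L^1[0,1]$, as the Rademacher functions show,
and for the whole space fixed points were obtained for \emph{affine}
nonexpansive maps \cite{HJ3,DJ}. To our knowledge, it has remained open
whether $L^1[0,1]$ has an equivalent norm with the fixed point property.

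In this paper we answer this question affirmatively and settle the
corresponding question for every von Neumann algebra $\M$: the predual
$\M_*$ can be renormed to have the fixed point property if and only if $\M$
is $\sigma$-finite. No trace is needed and $\M_*$ need not be separable. On
$L^1[0,1]$ one can take the rearrangement invariant norm given by
\begin{equation}\label{explicit}
\tn{f}^2=\sum_{m=1}^\infty 2^{-m}\inf_{g\in L^2}
\Big\{\|f-g\|_1^2+\frac1m\|g\|_2^2\Big\}.
\end{equation}

Our proof is different from Lin's. It rests on the non-commutative form of
the Kadec-Pe\l czy\'nski decomposition \cite{KP}, due to Randrianantoanina
\cite{R1,R2}, and follows the scheme by which Reich \cite{RE} extended
Browder's convergence theorem \cite{BR} to uniformly smooth spaces. In that
scheme one minimizes the asymptotic distance to a sequence of approximate
fixed points, as in \cite{ED}, and then uses the smoothness of the norm at a
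minimizer. In $\M_*$ there is no weak compactness to provide a minimizer, so
we decompose a minimizing sequence instead. For our norm, its
equi-integrable part has to converge, while its disjoint part acts on all
the relevant limits through a single number. The resulting pair, a vector
and a number, takes the place of the minimizer. The norm is a series of
$K$-functionals in the manner of \cite{DFJP}. A norm on $L^1$ that is smooth
in weakly compact sets of directions was constructed earlier, for other
purposes, by Borwein and Fitzpatrick \cite{BF}.

As applications, we renorm every separable subspace of the predual of a von
Neumann algebra, and we show that $\ell^1(\Gamma)$, with $\Gamma$
uncountable, is the only obstruction among subspaces of $L^1(\mu)$.

Our references are \cite{KR} and \cite{TAK} for von Neumann algebras, and
\cite{GK} for metric fixed point theory.

\section{Definitions and preliminary results}

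We fix a free ultrafilter $\U$ on $\mathbb N$ and write $\lim_{n,\U}$ for
limits along it. The closed unit ball of a Banach space $X$ is denoted by
$B_X$.

\begin{definition}
Let $C$ be a nonempty closed bounded convex subset of a Banach space
$(X,\tn{\cdot})$. A map $T:C\to C$ is \emph{nonexpansive} if
$\tn{Tx-Ty}\le\tn{x-y}$ for all $x,y\in C$. The space has the \emph{fixed
point property} if every such map, on every such set, has a fixed point. A
sequence $\{z_k\}_{k=1}^\infty$ in $C$ is an \emph{approximate fixed point
sequence} if $\tn{z_k-Tz_k}\to0$.
\end{definition}

Let $C$ and $T$ be as in the definition. For $w\in C$ and $0<t<1$, the
contraction principle gives a unique $w_t\in C$ with
\[
w_t=(1-t)w+tTw_t .
\]
We call $t\mapsto w_t$ the \emph{approximating curve} issued from $w$. Since
$\tn{w_t-Tw_t}\le(1-t)\operatorname{diam}C$, the set $C$ contains an
approximate fixed point sequence. The same then holds for each of its
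nonempty closed convex $T$-invariant subsets. The next lemma is a standard
consequence of nonexpansiveness.

\begin{lemma}\label{curve}
Let $\{z_k\}_{k=1}^\infty$ be an approximate fixed point sequence for $T$
and set $\psi(y)=\lim_{k,\U}\tn{z_k-y}$ for $y\in X$.
\begin{itemize}
\item[(i)] The function $\psi$ is convex and continuous, and
$\psi(Ty)\le\psi(y)$ for $y\in C$.
\item[(ii)] If $x\in C$ and $x=tTx$ for some $0<t<1$, then
$\psi(\alpha x)\ge\psi(x)$ for all $0\le\alpha\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Convexity and continuity are clear, and
$\tn{z_k-Ty}\le\tn{z_k-Tz_k}+\tn{z_k-y}$ gives the rest of (i). For (ii),
choose $0<\lambda\le1$ with $\lambda\alpha+(1-\lambda)/t=1$. Then
$x=\lambda\alpha x+(1-\lambda)Tx$, and (i) gives
$\psi(x)\le\lambda\psi(\alpha x)+(1-\lambda)\psi(x)$.
\end{proof}

Now let $\M$ be a von Neumann algebra. The usual norms of $\M$, of $\M_*$
and of Hilbert spaces are all written $\|\cdot\|$. For a projection $e\in\M$
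we put $e^\perp={\bf 1}-e$, and for $x\in\M_*$ we define $exe\in\M_*$ by
$(exe)(c)=x(ece)$.

\begin{definition}
A bounded sequence $\{d_k\}_{k=1}^\infty$ in $\M_*$ is \emph{disjoint} if
there are mutually orthogonal projections $e_k\in\M$ with $d_k=e_kd_ke_k$. A
sequence $\{z_k\}_{k=1}^\infty$ \emph{splits} as $z_k=u_k+d_k$ if
$\{u_k:k\ge1\}$ is relatively weakly compact and $\{d_k\}_{k=1}^\infty$ is
disjoint.
\end{definition}

The following decomposition is proved in \cite{R1} for semi-finite algebras
and in \cite{R2} in general (see also \cite{RX}).

\begin{theorem}\label{KP}
Every bounded sequence in the predual of a von Neumann algebra has a
subsequence that splits.
\end{theorem}

For the rest of this section, $\M$ is nonzero and $\sigma$-finite. We let it
act on a Hilbert space $\Hs$ with a cyclic and separating vector $\Omega$,
not necessarily of norm one. For $\xi,\eta\in\Hs$, let
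$\omega_{\xi,\eta}(c)=\langle c\xi,\eta\rangle$, so that
$e\omega_{\xi,\eta}e=\omega_{e\xi,e\eta}$. Every positive normal functional
is of the form $\omega_{\eta,\eta}$ \cite[Theorem~7.2.3]{KR}. By polar
decomposition, every $x\in\M_*$ can therefore be written as
\begin{equation}\label{vector}
x=\omega_{\xi,\eta},\qquad \|\xi\|^2=\|\eta\|^2=\|x\|.
\end{equation}
For $a\in B_{\M}$, define a conjugate-linear contraction $Q_a$ on $\M_*$ by
\[
(Q_ax)(c)=\overline{x(ac^*a)},\qquad c\in\M .
\]
In terms of vectors, $Q_a\omega_{\xi,\eta}=\omega_{a^*\eta,a\xi}$. We will
use three elementary inequalities.

\begin{lemma}\label{elementary}
Let $x\in\M_*$.
\begin{itemize}
\item[(i)] If $e\in\M$ is a projection, then
$\|exe\|+\|e^\perp xe^\perp\|\le\|x\|$.
\item[(ii)] If $\{e_k\}_{k=1}^\infty$ are mutually orthogonal projections,
then
\[
\sum_{k=1}^\infty\|x-e_k^\perp xe_k^\perp\|^2\le4\|x\|^2 .
\]
\item[(iii)] If $a\in B_{\M}$, then
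$\|x-Q_ax\|^2\le8\|x\|\big(\|x\|-\re x(a)\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x$ as in \eqref{vector}. The left side of (i) is at most
$\|e\xi\|\|e\eta\|+\|e^\perp\xi\|\|e^\perp\eta\|\le\|\xi\|\|\eta\|$.

For (ii), we have
$x-e_k^\perp xe_k^\perp=\omega_{e_k\xi,\eta}+\omega_{e_k^\perp\xi,e_k\eta}$.
The square of its norm is at most $2\|x\|(\|e_k\xi\|^2+\|e_k\eta\|^2)$, and
we sum over $k$.

For (iii), expanding the squares shows that $\|\xi-a^*\eta\|^2$ and
$\|\eta-a\xi\|^2$ are both at most $2(\|x\|-\re x(a))$. It remains to note
that $x-Q_ax=\omega_{\xi-a^*\eta,\eta}+\omega_{a^*\eta,\eta-a\xi}$.
\end{proof}

Let $H=\Hs\oplus\overline{\Hs}$, where $\overline{\Hs}$ is the conjugate
Hilbert space, and consider the linear operator
\[
J:H\to\M_*,\qquad J(\xi,\eta)=\omega_{\xi,\Omega}+\omega_{\Omega,\eta}.
\]
It satisfies $\|J\|^2\le2\|\Omega\|^2$. For $a\in\M$, put
\[
|a|_\Omega=\big(\|a\Omega\|^2+\|a^*\Omega\|^2\big)^{1/2}
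=\sup_{h\in B_H}|(Jh)(a)|.
\]
Since $Q_aJ(\xi,\eta)=\omega_{a^*\Omega,a\xi}+\omega_{a^*\eta,a\Omega}$, we
have for $a\in B_{\M}$ and $h\in H$,
\begin{equation}\label{small}
|(Jh)(a)|\le|a|_\Omega\|h\|\qquad\text{and}\qquad
\|Q_aJh\|\le|a|_\Omega\|h\|.
\end{equation}

The last lemma of this section is a well-known reformulation of Akemann's
criterion for weak compactness.

\begin{lemma}\label{generation}
If $K\subset\M_*$ is relatively weakly compact and $\theta>0$, then there is
$L>0$ such that $K\subset L\,J(B_H)+\theta B_{\M_*}$. In particular, $J$ has
dense range.
\end{lemma}

\begin{proof}
By Akemann's theorem (\cite{AK}; see \cite[Theorem~III.5.4]{TAK}), there is
a positive $\omega\in\M_*$ such that $\sup_{u\in K}|u(a_i)|\to0$ whenever
$a_i\in B_{\M}$ and $\omega(a_i^*a_i+a_ia_i^*)\to0$. If $a_i\in B_{\M}$ and
$|a_i|_\Omega\to0$, then $a_i$ and $a_i^*$ tend strongly to zero because
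$\Omega$ is separating, and so $\omega(a_i^*a_i+a_ia_i^*)\to0$. Hence there
is $\delta>0$ such that $|u(a)|\le\theta$ whenever $u\in K$, $a\in B_{\M}$
and $|a|_\Omega\le\delta$. For $L>\delta^{-1}\sup_{u\in K}\|u\|$ we get
\[
|u(a)|\le L|a|_\Omega+\theta\|a\|,\qquad u\in K,\ a\in\M .
\]
The right side is the support function of the convex set
$L\,J(B_H)+\theta B_{\M_*}$, which is closed because $J(B_H)$ is weakly
compact. The Hahn-Banach theorem gives the inclusion.
\end{proof}

\section{Lin's theorem for preduals of von Neumann algebras}

We can now state our main theorem.

\begin{theorem}\label{main}
Let $\M$ be a $\sigma$-finite von Neumann algebra and let $\epsilon>0$.
There is a norm $\tn{\cdot}$ on $\M_*$ with
\[
\tn{x}\le\|x\|\le(1+\epsilon)\tn{x},\qquad x\in\M_*,
\]
such that $(\M_*,\tn{\cdot})$ has the fixed point property. More precisely,
if $C\subset\M_*$ is nonempty, closed, bounded and convex, and $T:C\to C$ is
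nonexpansive for $\tn{\cdot}$, then:
\begin{itemize}
\item[(i)] for every $w\in C$, the approximating curve $w_t$ converges in
norm, as $t\to1$, to a fixed point $Pw$ of $T$;
\item[(ii)] $P$ is a nonexpansive retraction of $C$ onto the set of fixed
points of $T$.
\end{itemize}
\end{theorem}

We first define the norm, then prove four lemmas about it, and finally
deduce the theorem. We may assume that $\M\ne0$. We keep the notation of
Section~2 and scale $\Omega$ so that $2\|\Omega\|^2=\epsilon$. Thus
$\|J\|^2\le\epsilon$.

For $x\in\M_*$, $s\ge0$ and $m\ge1$, set
\begin{equation}\label{Nm}
N_m(x,s)=\min_{h\in H}
\Big(\big(\|x-Jh\|+s\big)^2+\frac1m\|h\|^2\Big)^{1/2},
\end{equation}
and
\[
N(x,s)=\Big(\sum_{m=1}^\infty2^{-m}N_m(x,s)^2\Big)^{1/2},
\qquad \tn{x}=N(x,0).
\]
The variable $s$ will record the size of a disjoint sequence. The minimum in
\eqref{Nm} is attained at a unique point, since the expression under the
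root is a continuous, strictly convex and coercive function of $h$. When
$s=0$, we denote this point by $h_m(x)$.

The functions $N_m$ and $N$ are subadditive and positively homogeneous in
$(x,s)$. They do not change when $x$ is multiplied by a scalar of modulus
one, and
\begin{equation}\label{lip}
|N(x,s)-N(x',s')|\le\|x-x'\|+|s-s'|.
\end{equation}
Taking $h=0$ gives $N_m(x,s)\le\|x\|+s$. On the other hand,
$\|x\|+s\le(\|x-Jh\|+s)+\sqrt\epsilon\,\|h\|$ for every $h$, so the
Cauchy-Schwarz inequality gives
$(\|x\|+s)^2\le(1+\epsilon m)N_m(x,s)^2$. By Jensen's inequality,
$\sum_m2^{-m}(1+\epsilon m)^{-1}\ge(1+2\epsilon)^{-1}$. Therefore
\begin{equation}\label{equiv}
N(x,s)\le\|x\|+s\le(1+\epsilon)N(x,s),
\end{equation}
and $\tn{\cdot}$ is a norm satisfying the required estimates.

If we test $N_m(\frac{x+y}2,0)$ at $\frac12(h_m(x)+h_m(y))$ and use the
parallelogram law in $H$, we find
\[
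\frac{\|h_m(x)-h_m(y)\|^2}{4m}\le
\frac{N_m(x,0)^2+N_m(y,0)^2}2-N_m\Big(\frac{x+y}2,0\Big)^2 .
\]
Summing with the weights $2^{-m}$ and keeping one term on the left, we
obtain for every $m\ge1$,
\begin{equation}\label{convex}
\|h_m(x)-h_m(y)\|^2\le m2^{m+2}
\Big(\frac{\tn{x}^2+\tn{y}^2}2-\tn{\tfrac12(x+y)}^2\Big).
\end{equation}

The first lemma says that $Jh_m$ recovers the weakly compact part of a
decomposition. Call $\sigma\in\M_*$ \emph{$\delta$-concentrated} if there is
$a\in B_{\M}$ with
\[
|a|_\Omega\le\delta\qquad\text{and}\qquad\re\sigma(a)\ge\|\sigma\|-\delta .
\]

\begin{lemma}\label{recover}
Let $K\subset\M_*$ be relatively weakly compact and let $R,\rho>0$. There
are $m\ge1$ and $\delta>0$ such that
\[
\|Jh_m(u+\sigma)-u\|\le\rho
\]
whenever $u\in K$, $\|\sigma\|\le R$ and $\sigma$ is $\delta$-concentrated.
\end{lemma}

\begin{proof}
Choose $\theta>0$ with $2\sqrt{40\theta(R+2\theta)}+2\theta\le\rho$, and let
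$L$ be given by Lemma~\ref{generation}. Fix $m\ge L^2/\theta^2$ and set
\[
L'=L+\sqrt m\,(R+2\theta),\qquad\delta=\min\{\theta,\theta/L'\}.
\]
Let $u$ and $\sigma$ be as in the statement, and let $a$ witness that
$\sigma$ is $\delta$-concentrated. Choose $g\in H$ with $\|g\|\le L$ and
$\|u-Jg\|\le\theta$. Put
\[
h=h_m(u+\sigma),\qquad r=u-Jh,\qquad y=\sigma+r .
\]
Comparing $h$ with $g$ in \eqref{Nm}, we get
\[
\|y\|^2+\frac1m\|h\|^2\le(\|\sigma\|+\theta)^2+\theta^2
\le(\|\sigma\|+2\theta)^2 .
\]
Hence $\|y\|\le\|\sigma\|+2\theta$ and $\|g-h\|\le L'$. Since
$r=(u-Jg)+J(g-h)$, it follows from \eqref{small} that
\[
|r(a)|\le2\theta\qquad\text{and}\qquad\|Q_ar\|\le2\theta .
\]
In particular, $\re y(a)\ge\|\sigma\|-3\theta\ge\|y\|-5\theta$. By
Lemma~\ref{elementary}(iii), both $\|y-Q_ay\|$ and $\|\sigma-Q_a\sigma\|$
are at most $\sqrt{40\theta(R+2\theta)}$. The identity
\[
r=(y-Q_ay)-(\sigma-Q_a\sigma)+Q_ar
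\]
now gives $\|r\|\le\rho$.
\end{proof}

We use this to describe minimizing sequences.

\begin{lemma}\label{minimizing}
Let $\{x_n\}_{n=1}^\infty$ be a sequence in $\M_*$ that splits, and set
\[
\varphi(y)=\lim_{n,\U}\tn{y-x_n}^2,\qquad y\in\M_* .
\]
Let $C\subset\M_*$ be convex, and let $\{z_k\}_{k=1}^\infty$ be a sequence
in $C$ with $\varphi(z_k)\to\inf_C\varphi$. If it splits as $z_k=u_k+d_k$,
then $\{u_k\}_{k=1}^\infty$ converges in norm.
\end{lemma}

\begin{proof}
Let $\{x_n\}_{n=1}^\infty$ split as $x_n=v_n+f_n$. Write $d_k=e_kd_ke_k$ and
$f_n=q_nf_nq_n$, where $\{e_k\}_{k=1}^\infty$ and $\{q_n\}_{n=1}^\infty$ are
two sequences of mutually orthogonal projections. Given $\rho>0$, let $m$
and $\delta$ be given by Lemma~\ref{recover} for
\[
K=\{u_k-v_n:k,n\ge1\},\qquad R=1+\sup_k\|d_k\|+\sup_n\|f_n\|.
\]

We claim that there is $k_0$ such that for each $k\ge k_0$, the set of $n$
for which $d_k-f_n$ is $\delta$-concentrated belongs to $\U$. Choose
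contractions $a_k\in e_k\M e_k$ and $b_n\in q_n\M q_n$ with
$d_k(a_k)=\|d_k\|$ and $f_n(b_n)=\|f_n\|$. Then
\[
a_{k,n}=a_k-e_k^\perp b_ne_k^\perp
\]
is a contraction, and
\[
|a_{k,n}|_\Omega\le\sqrt2\,\|e_k\Omega\|+\sqrt2\,\|q_ne_k^\perp\Omega\|.
\]
Both sequences of projections tend strongly to zero, so
$\lim_k\lim_{n,\U}|a_{k,n}|_\Omega=0$. Next, put
$\gamma_{k,n}=\|f_n-e_k^\perp f_ne_k^\perp\|$. Since
$(e_k^\perp f_ne_k^\perp)(a_k)=0$, we have $|f_n(a_k)|\le\gamma_{k,n}$. Thus
\begin{align*}
\re(d_k-f_n)(a_{k,n})
&=\|d_k\|-\re f_n(a_k)+\re(e_k^\perp f_ne_k^\perp)(b_n)\\
&\ge\|d_k\|+\|f_n\|-2\gamma_{k,n}\\
&\ge\|d_k-f_n\|-2\gamma_{k,n}.
\end{align*}
By Lemma~\ref{elementary}(ii), the numbers $\lim_{n,\U}\gamma_{k,n}$ are
square summable in $k$, so they tend to zero. This proves the claim.

Since $z_k-x_n=(u_k-v_n)+(d_k-f_n)$, Lemma~\ref{recover} gives
\[
\lim_{n,\U}\|Jh_m(z_k-x_n)-(u_k-v_n)\|\le\rho,\qquad k\ge k_0 .
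\]
For $k,l\ge k_0$, we use \eqref{convex} and the fact that
$\frac12(z_k+z_l)\in C$ to obtain
\begin{align*}
\|u_k-u_l\|
&\le2\rho+\|J\|\lim_{n,\U}\|h_m(z_k-x_n)-h_m(z_l-x_n)\|\\
&\le2\rho+\|J\|\Big[m2^{m+2}
\Big(\frac{\varphi(z_k)+\varphi(z_l)}2-\inf_C\varphi\Big)\Big]^{1/2}.
\end{align*}
The last term tends to zero as $k,l\to\infty$. Since $\rho$ was arbitrary,
$\{u_k\}_{k=1}^\infty$ is a Cauchy sequence.
\end{proof}

We turn to the disjoint part. The next lemma shows that a limit along a
disjoint sequence can be interchanged with a limit along an arbitrary
bounded sequence.

\begin{lemma}\label{exchange}
Let $\{d_k\}_{k=1}^\infty$ be a disjoint sequence with $\|d_k\|\to s$. For
every bounded sequence $\{y_n\}_{n=1}^\infty$ in $\M_*$,
\[
\lim_{k\to\infty}\lim_{n,\U}\tn{y_n+d_k}=\lim_{n,\U}N(y_n,s).
\]
In particular, $\lim_{k\to\infty}\tn{y+d_k}=N(y,s)$ for every $y\in\M_*$.
\end{lemma}

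\begin{proof}
We first show that if $e$ is a projection, $d=ede$ and $y\in\M_*$, then
\begin{equation}\label{additive}
0\le N(y,\|d\|)-\tn{y+d}\le
2\|y-e^\perp ye^\perp\|+4\|e\Omega\|\,\|y+d\|.
\end{equation}
The first inequality follows from $\|y+d-Jh\|\le\|y-Jh\|+\|d\|$. For the
second, fix $m$ and let $h=(\xi,\eta)=h_m(y+d)$, so that
$\|h\|\le\sqrt m\,\|y+d\|$. Set
\[
h'=(e^\perp\xi,e^\perp\eta),\quad
\gamma=\|y-e^\perp ye^\perp\|,\quad
\kappa_m=\sqrt{2m}\,\|e\Omega\|\,\|y+d\|.
\]
Then $\|h'\|\le\|h\|$ and $\|eye\|\le\gamma$. The functionals
\begin{align*}
e(Jh)e&=\omega_{e\xi,e\Omega}+\omega_{e\Omega,e\eta},\\
Jh'-e^\perp(Jh)e^\perp
&=\omega_{e^\perp\xi,e\Omega}+\omega_{e\Omega,e^\perp\eta}
\end{align*}
both have norm at most $\kappa_m$. By Lemma~\ref{elementary}(i),
\begin{align*}
\|y+d-Jh\|
&\ge\|d+eye-e(Jh)e\|+\|e^\perp ye^\perp-e^\perp(Jh)e^\perp\|\\
&\ge\|d\|+\|y-Jh'\|-2\gamma-2\kappa_m .
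\end{align*}
Testing $N_m(y,\|d\|)$ at $h'$, we get
\[
N_m(y,\|d\|)\le N_m(y+d,0)+2\gamma+2\kappa_m .
\]
Minkowski's inequality and $\sum_m m2^{-m}=2$ now give \eqref{additive}.

Write $d_k=e_kd_ke_k$ with mutually orthogonal projections $e_k$. Then
$\|e_k\Omega\|\to0$, and Lemma~\ref{elementary}(ii) gives
\[
\lim_{k\to\infty}\lim_{n,\U}\|y_n-e_k^\perp y_ne_k^\perp\|=0 .
\]
The lemma follows from \eqref{additive} and \eqref{lip}.
\end{proof}

The last lemma is the smoothness step of Reich's argument, with a pair
$(z,s)$ in the role of the minimizer.

\begin{lemma}\label{smooth}
Let $\{x_n\}_{n=1}^\infty$ be a bounded sequence in $\M_*$, $z\in\M_*$ and
$s\ge0$. For $\alpha,\beta\ge0$, set
\[
G(\alpha,\beta)=\lim_{n,\U}N(\beta z-\alpha x_n,\beta s)^2 .
\]
Assume that $G(\alpha,1)\ge G(1,1)$ and $G(1,\beta)\ge G(1,1)$ for all
$\alpha,\beta\in[0,1]$. Then $s=0$ and $\lim_{n,\U}\|z-x_n\|=0$.
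\end{lemma}

\begin{proof}
Let $0<\lambda<1$. Since $G$ is homogeneous of degree two,
\[
G(1,1+\lambda)=(1+\lambda)^2G\Big(\frac1{1+\lambda},1\Big)
\ge(1+2\lambda)G(1,1).
\]
Together with $G(1,1-\lambda)\ge G(1,1)$, this gives
\begin{equation}\label{corner}
2\lambda\,G(1,1)\le G(1,1+\lambda)+G(1,1-\lambda)-2G(1,1).
\end{equation}

To estimate the right side, fix $\theta>0$ and choose $g\in H$ with
$\|z-Jg\|\le\theta$. Put $B=s+\sup_n\|z-x_n\|$. Fix $m$ and $n$, write
$y=z-x_n$, and let $h$ attain the minimum that defines $N_m(y,s)$. Then
$A=\|y-Jh\|+s$ satisfies $A\le N_m(y,s)\le B$. Testing at $h\pm\lambda g$,
we get
\[
N_m\big(y\pm\lambda z,(1\pm\lambda)s\big)^2\le
(A+\lambda\theta\pm\lambda s)^2+\frac1m\|h\pm\lambda g\|^2 .
\]
The sum of the right sides over the two signs is at most
\[
2N_m(y,s)^2+4\lambda\theta B+2\lambda^2\big(\theta^2+s^2+\|g\|^2\big).
\]
We sum over $m$ with the weights $2^{-m}$, take the limit along $\U$ and
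compare with \eqref{corner}. The result is
\[
G(1,1)\le2\theta B+\lambda\big(\theta^2+s^2+\|g\|^2\big).
\]
Letting first $\lambda\to0$ and then $\theta\to0$, we obtain $G(1,1)=0$. The
conclusion follows from \eqref{equiv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
To prove (i), we may translate $C$ and $T$ so that $w=0$. Then $0\in C$ and
$w_t=tTw_t$.

\smallskip
\noindent{\it Step 1: If $t_n\to1$, then $x_n=w_{t_n}$ has a subsequence
that converges to a fixed point of $T$.}

By Theorem~\ref{KP}, we may assume that $\{x_n\}_{n=1}^\infty$ splits. Let
\[
\varphi(y)=\lim_{n,\U}\tn{y-x_n}^2,\qquad r=\inf_C\varphi .
\]
Since $\{x_n\}_{n=1}^\infty$ is an approximate fixed point sequence,
Lemma~\ref{curve}(i) shows that the nonempty sets
$\{y\in C:\varphi(y)\le r+1/k\}$ are closed, convex and $T$-invariant. We
can therefore choose $z_k\in C$ with
\[
\varphi(z_k)\le r+1/k\qquad\text{and}\qquad\tn{z_k-Tz_k}\le1/k .
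\]
Using Theorem~\ref{KP} again, we pass to a subsequence that splits as
$z_k=u_k+d_k$ and for which $\|d_k\|$ converges to some $s\ge0$. By
Lemma~\ref{minimizing}, $u_k$ converges in norm to some $z\in\M_*$. (At this
stage we do not know that $z\in C$.) Let $G$ be defined from
$\{x_n\}_{n=1}^\infty$, $z$ and $s$ as in Lemma~\ref{smooth}.

Let $0\le\beta\le1$. Lemma~\ref{exchange}, applied to $y_n=\beta z-x_n$ and
to the disjoint sequence $\{\beta d_k\}_{k=1}^\infty$, gives
\[
G(1,\beta)=\lim_{k\to\infty}\varphi(\beta z_k).
\]
For $\beta=1$ this says that $G(1,1)=r$. Since $0\in C$, we have
$\beta z_k\in C$, and so
\[
G(1,\beta)\ge r=G(1,1).
\]

Lemma~\ref{exchange} also gives $\lim_k\tn{z_k-y}=N(z-y,s)$ for every
$y\in\M_*$. Now $\{z_k\}_{k=1}^\infty$ is an approximate fixed point
sequence and $x_n=t_nTx_n$. By Lemma~\ref{curve}(ii),
\[
N(z-\alpha x_n,s)\ge N(z-x_n,s),\qquad0\le\alpha\le1,\ n\ge1 .
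\]
Thus $G(\alpha,1)\ge G(1,1)$ for $0\le\alpha\le1$.

By Lemma~\ref{smooth}, $\lim_{n,\U}\|z-x_n\|=0$, so a subsequence of
$\{x_n\}_{n=1}^\infty$ converges to $z$. Consequently $z\in C$ and $Tz=z$.

\smallskip
\noindent{\it Step 2: The curve $w_t$ has only one cluster point as
$t\to1$.}

Let $z$ and $z'$ be two cluster points. Both are fixed by $T$. Applying
Lemma~\ref{curve}(ii) to the constant sequence $z$, we get
$\tn{z-\alpha w_t}\ge\tn{z-w_t}$ for $0\le\alpha\le1$ and $0<t<1$. Passing
to the limit, and then exchanging the roles of $z$ and $z'$, we obtain for
$\alpha,\beta\in[0,1]$,
\[
\tn{z-\alpha z'}\ge\tn{z-z'}\qquad\text{and}\qquad
\tn{\beta z-z'}\ge\tn{z-z'} .
\]
Lemma~\ref{smooth}, with $s=0$ and $x_n=z'$ for all $n$, gives $z=z'$.
Steps 1 and 2 together prove (i).

\smallskip
For (ii), let $w,w'\in C$. From
$\tn{w_t-w'_t}\le(1-t)\tn{w-w'}+t\tn{w_t-w'_t}$ we get
$\tn{w_t-w'_t}\le\tn{w-w'}$, so $P$ is nonexpansive. If $Tw=w$, then $w_t=w$
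for all $t$, so $Pw=w$.
\end{proof}

\begin{remarks}
(1) Suppose that $\M$ has a faithful normal tracial state $\tau$. Take
$\Hs=L^2(\M,\tau)$ and $\Omega=\sqrt{\epsilon/2}\,{\bf 1}$, and identify
$\M_*$ with $L^1(\M,\tau)$. Then
$J(\xi,\eta)=\sqrt{\epsilon/2}\,(\xi+\eta^*)$, and the least value of
$\|h\|^2$ subject to $Jh=g$ is $\|g\|_2^2/\epsilon$. Hence
\[
\tn{x}^2=\sum_{m=1}^\infty2^{-m}\inf_{g\in L^2(\M,\tau)}
\Big\{\|x-g\|_1^2+\frac1{\epsilon m}\|g\|_2^2\Big\}.
\]
For $\M=L^\infty[0,1]$ and $\epsilon=1$, this is \eqref{explicit}. In
particular, a non-reflexive rearrangement invariant function space on
$[0,1]$ can have the fixed point property.

(2) The fixed point property passes to closed real-linear subspaces. The
theorem therefore covers real $L^1(\mu)$, for $\sigma$-finite $\mu$, and the
self-adjoint part of $\M_*$.

(3) One cannot take $\epsilon=0$ unless $\M$ is finite dimensional, since
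non-reflexive subspaces of $\M_*$ fail the fixed point property for the
usual norm \cite{R2}.
\end{remarks}

The assumption of $\sigma$-finiteness is also necessary. To see this we use
the theorem of Dowling, Lennard and Turett \cite{DLT} that, for uncountable
$\Gamma$, no equivalent norm on $\ell^1(\Gamma)$ has the fixed point
property.

\begin{corollary}\label{characterization}
For a von Neumann algebra $\M$, the following are equivalent:
\begin{itemize}
\item[(a)] $\M$ is $\sigma$-finite;
\item[(b)] $\M_*$ has an equivalent norm with the fixed point property;
\item[(c)] $\M_*$ has no subspace isomorphic to $\ell^1(\Gamma)$ with
$\Gamma$ uncountable.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem~\ref{main} gives (a)$\Rightarrow$(b), and the result just quoted
gives (b)$\Rightarrow$(c). If (a) fails, there is an uncountable family
$\{e_\gamma\}_{\gamma\in\Gamma}$ of mutually orthogonal nonzero projections.
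Normal states supported under these projections span an isometric copy of
$\ell^1(\Gamma)$, so (c) fails.
\end{proof}

For separable subspaces, no assumption on the algebra is needed.

\begin{corollary}
Every separable Banach space that embeds isomorphically into the predual of
a von Neumann algebra has an equivalent norm with the fixed point property.
This applies to the trace class on $\ell^2$, to the Hardy space $H^1$ of the
disc, and to the Fourier algebra $A(G)$ of every second countable locally
compact group $G$.
\end{corollary}

\begin{proof}
Let $X\subset\M_*$ be a separable closed subspace, and let
$\{x_n\}_{n=1}^\infty$ be dense in $B_X$. Let $e$ be the support projection
of the positive normal functional $\sum_n2^{-n}(|x_n|+|x_n^*|)$. Then
$e\M e$ is $\sigma$-finite and $x=exe$ for all $x\in X$. Thus $X$ embeds
isometrically into $(e\M e)_*$, and we restrict to $X$ the norm given by
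Theorem~\ref{main}. The three examples are separable, and they lie in the
preduals of $\mathcal B(\ell^2)$, $L^\infty(\mathbb T)$ and the von Neumann
algebra of $G$ respectively.
\end{proof}

In the commutative case we can treat all subspaces.

\begin{corollary}
Let $\mu$ be an arbitrary measure. A closed subspace $X$ of $L^1(\mu)$ has
an equivalent norm with the fixed point property if and only if it has no
subspace isomorphic to $\ell^1(\Gamma)$ with $\Gamma$ uncountable.
\end{corollary}

\begin{proof}
The condition is necessary by \cite{DLT}. For the converse, regard
$L^1(\mu)$ as a subspace of its bidual, which is the space of measures
$C(S)^*$ on some compact space $S$. By a lemma of Rosenthal
\cite[Lemma~1.3]{RO}, a closed subspace of $C(S)^*$ either contains a
subspace isomorphic to $\ell^1(\Gamma)$ with $\Gamma$ uncountable, or is
contained in $L^1(\nu)$ for a finite positive measure $\nu$ on $S$. In the
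second case Theorem~\ref{main} applies.
\end{proof}

The decomposition of \cite{R1} holds in many symmetric spaces of measurable
operators. Lemma~\ref{exchange}, however, depends on the additivity of the
$L^1$-norm on disjoint elements, and our proof does not extend to those
spaces as it stands.

\medskip
\noindent{\bf Problem:}
{\it Let $E$ be a symmetric Banach function space on $\mathbb R^+$ with a
non-trivial lower estimate, and let $(\M,\tau)$ be semi-finite and
$\sigma$-finite. Does $E(\M,\tau)$ have an equivalent norm with the fixed
point property?}

\end{document}
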